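\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[shortlabels]{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{convention*}{Convention}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{example*}{Example}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\F}{\mathbb F}
\newcommand{\bS}{\mathbb S}\newcommand{\T}{\mathbb T}\newcommand{\CP}{\mathbb CP}
\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Homeo}{\mathrm{Homeo}}
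\newcommand{\hAut}{\mathrm{hAut}}\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Wh}{\mathrm{Wh}}\newcommand{\THH}{\mathrm{THH}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\trf}{\mathrm{trf}}\newcommand{\rk}{\mathrm{rk}}
\newcommand{\lra}{\longrightarrow}

\title[Infinite generation in automorphism spaces]{Infinite generation in automorphism spaces of manifolds with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bustamante, Krannich, and Kupers proved that the higher homotopy groups of $B\Diff_\partial(M)$ are finitely generated if $M$ has even dimension at least $6$ and finite fundamental group. We prove a converse. For every compact manifold $M$ of dimension at least $7$ whose fundamental group is infinite and residually finite, or satisfies a much weaker condition on conjugacy classes, infinitely many homotopy groups of $B\Diff_\partial(M)$ and $B\Homeo_\partial(M)$ are not finitely generated. In even dimensions at least $8$, a residually finite fundamental group is finite if and only if $\pi_{12}(B\Diff_\partial(M))$ is finitely generated. The proof constructs bundles from cyclically symmetric families of handles and detects them by the stable homotopy class $\alpha_1\beta_1$.
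\end{abstract}

\maketitle
\tableofcontents

\begin{convention*}
Unless stated otherwise, $M$ is a compact connected smooth $d$-manifold. It may have boundary and need not be orientable.
\end{convention*}

The known finiteness theorems for diffeomorphism groups in high dimensions all restrict the fundamental group. Sullivan \cite{Sul} treated mapping class groups of $1$-connected manifolds, and Kupers \cite{Kup} all homotopy groups in the $2$-connected case. Bustamante, Krannich, and Kupers \cite[Theorems A and 6.1]{BKK} showed that the higher homotopy groups of $B\Diff_\partial(M)$ are finitely generated whenever $d\ge6$ is even and $\pi_1(M)$ is finite. This raises the question of whether finite generation \emph{characterises} manifolds with finite fundamental group.

There is a good deal of evidence that it does. Infinite generation has been found for tori \cite{Hat,HS}, for solid tori \cite{GKM,FO,BG,Wat,BRW}, and recently for products of a circle with $1$-connected spin manifolds \cite{FME}. Less is known for general $M$. A criterion of Hsiang and Sharpe \cite[Proposition 2.2]{HS} assumes that $\pi_1(\hAut(M))$ is finitely generated, and an argument outlined in \cite[Section 7]{BKK} assumes that $\pi_1(M)$ surjects onto $\Z$ and that $d$ is large.

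The difficulty is that a bundle implanted in $M$ along a circle may be trivialised by the rest of the manifold. For example, the classical $p$-torsion classes of the solid torus $S^1\times D^{2r-1}$ vanish after a connected sum with $S^r\times S^r$ (see \cite[Remark 1.1]{BRW}). We construct classes that survive in every manifold.

\begin{definition*}
For a prime $p$, we say that $\pi_1(M)$ has \emph{many $p$th powers} if the $p$th powers of its orientation-preserving elements lie in infinitely many conjugacy classes.
\end{definition*}

This holds for all $p$ if $\pi_1(M)$ is infinite and residually finite, or contains an undistorted infinite cyclic subgroup, or contains elements of arbitrarily large finite order (Lemma~\ref{lem:groups}). In particular it holds for all infinite fundamental groups that are linear, hyperbolic, acylindrically hyperbolic, $\mathrm{CAT}(0)$, or elementary amenable.

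\begin{atheorem}\label{thm:main}
Let $d\ge7$ and let $p$ be an odd prime, with $p\ge5$ if $d$ is odd. Put
\[
n=\begin{cases}2p(p-1)&\text{if $d$ is even,}\\ 2p(p-1)+2&\text{if $d$ is odd.}\end{cases}
\]
If $\pi_1(M)$ has many $p$th powers, then $\pi_n(B\Diff_\partial(M))$ contains an infinite direct sum of copies of $\Z/p$.
\end{atheorem}

The degree $n$ depends only on $p$ and the parity of $d$, and it may lie far outside the concordance stable range. Together with \cite{BKK}, the case $p=3$ gives a characterisation.

\begin{acorollary}\label{cor:iff}
Let $d\ge8$ be even. Assume that $\pi_1(M)$ is residually finite or, more generally, that it is finite or has many third powers. Then the following are equivalent.
\begin{enumerate}
\item The group $\pi_1(M)$ is finite.
\item The groups $\pi_r(B\Diff_\partial(M))$ are finitely generated for all $r\ge2$.
\item The identity component of $\Diff_\partial(M)$ is weakly equivalent to a CW complex with finite skeleta.
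\item The group $\pi_{12}(B\Diff_\partial(M))$ is finitely generated.
\end{enumerate}
\end{acorollary}

\begin{remark*}
Theorem~\ref{thm:main} also holds for $\Diff(M)$, $\Homeo_\partial(M)$, and $\Homeo(M)$. In the last two cases $M$ may be any compact connected topological manifold.
\end{remark*}

\subsection*{Embedding spaces}
The finiteness theorem for embedding spaces \cite[Theorem C]{BKK} has a converse of the same kind.

\begin{atheorem}\label{thm:emb}
Let $d$, $p$, and $n$ be as in Theorem~\ref{thm:main}, and let $N\subset\mathrm{int}(M)$ be a compact submanifold. Suppose that, at some basepoint, the $p$th powers of the elements of $\ker(\pi_1(M\setminus N)\to\pi_1(M))$ lie in infinitely many conjugacy classes of $\pi_1(M\setminus N)$. Then $\pi_n(\Emb(N,M),\mathrm{inc})$ is not finitely generated.
\end{atheorem}

\begin{example*}
The hypothesis holds for all $p$ if $N$ has codimension two and a meridian has infinite order in $H_1(M\setminus N)$. So for $d\ge7$, every path component of $\Emb(S^{d-2},S^d)$ has infinitely many homotopy groups that are not finitely generated.
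\end{example*}

\subsection*{A characteristic class}
These results follow from a statement that holds for arbitrary fundamental groups. Write $\bS$ for the sphere spectrum, $\cC$ for the set of nontrivial conjugacy classes of $\pi_1(M)$, and
\[
\Pi_n(M)\coloneqq\ker\big(\pi_n(B\Homeo(M))\to\pi_n(B\hAut(M))\big)
\]
for the group of fibre homotopically trivial bundles over $S^n$. Recall that $\alpha_1\beta_1\in\pi_{2p^2-5}(\bS)$ has order $p$.

\begin{atheorem}\label{thm:class}
Let $d$, $p$, and $n$ be as in Theorem~\ref{thm:main}. There is an element $\xi\in\pi_n(B\Diff_\partial(S^1\times D^{d-1}))$ of $p$-power order, and for every compact connected topological $d$-manifold $M$ a homomorphism
\[
\textstyle\kappa\colon\Pi_n(M)\lra\bigoplus_{\cC}\pi_{2p^2-5}(\bS)_{(p)},
\]
with the following property. If $\xi_t$ is obtained by extending $\xi$ along an embedding $S^1\times D^{d-1}\hookrightarrow\mathrm{int}(M)$ whose core represents $t\in\pi_1(M)$, then $\xi_t$ lies in $\Pi_n(M)$ and
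\[
\kappa(\xi_t)=\alpha_1\beta_1\cdot\big([t^p]+[t^{-p}]\big).
\]
Here the trivial conjugacy class is to be read as zero.
\end{atheorem}

The invariant $\kappa$ is a trace of the parametrised Whitehead torsion of a fibre homotopy trivialisation. It is designed to vanish on every family of automorphisms of a perfect module over $S^n$. This makes it independent of the trivialisation, with no knowledge of $\hAut(M)$. It also means that $\xi$ cannot come from a sphere's worth of invertible matrices. Instead we arrange $p$ cancelling pairs of handles in a cycle, link each pair with the next by $\alpha_1$, and let the monodromy rotate the cycle. The torsion is then governed by the $p$th extended power of $\alpha_1$, which contains $\beta_1$ by a theorem of Toda.

Several ingredients have a history. Realising matrices by families of handles goes back to Hatcher and Wagoner \cite{HW} and to Hatcher's construction (see \cite{Igu}). Traces with values in free loop spaces are used to detect torsion invariants in \cite{BHM,GN}, and to obstruct manifold bundles in \cite{NSt}. Cyclic matrices underlie the Verschiebung operators of \cite{GKM} and Fuller's construction in the theory of periodic points (see \cite{MP}).

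\subsection*{On the assumptions}

\subsubsection*{Groups with few conjugacy classes}
We do not prove the converse for every infinite group. Up to finite ambiguity, $\xi_t$ depends only on the conjugacy class of $t$, so an infinite group with finitely many conjugacy classes would require a different construction.

\subsubsection*{Small dimensions}
The bound $d\ge7$ is needed only for the construction of $\xi$ in Section~\ref{sec:geometry}. We make no claim for $d\le6$.

\subsubsection*{Odd dimensions}
The parity assumption in Corollary~\ref{cor:iff} is inherited from \cite{BKK}. For odd $d\ge7$, the implication from (iv) to (i) holds with fifth powers and $\pi_{42}$.

\section{Torsion invariants of manifold bundles}\label{sec:torsion}

Fix $d$ and $p$ as in Theorem~\ref{thm:main}. Let $\delta=1$ if $d$ is even and $\delta=2$ if $d$ is odd, and put
\[
k\coloneqq2p-3,\qquad j\coloneqq p-2+2\delta,\qquad m\coloneqq p-2-\delta.
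\]
Then $j$ and $d+\delta$ are odd, and
\begin{equation}\label{eq:numbers}
n=pk+j,\qquad j\le2p-3,\qquad0\le m\le p-3,\qquad n+1+2m=2p^2-5<2pk.
\end{equation}
All group actions on spectra are meant in the Borel sense.

\subsection{Parametrised Whitehead torsion}
For a group $\pi$, let $\Wh(\pi)$ be the cofibre of the assembly map $B\pi_+\wedge K(\bS)\to K(\bS[\pi])$. It is contractible for the trivial group. A family $P$ of perfect $\bS[\pi]$-modules over a finite complex $X$ determines a map $\chi(P)\colon X\to\Omega^\infty\Wh(\pi)$. An automorphism $f$ of $P$ determines a self-homotopy of this map, and hence a class
\[
[f]\in[\Sigma^{\infty+1}X_+,\Wh(\pi)].
\]
We use the same notation for the corresponding class in $K$-theory.

Let $E\to X$ be a bundle of compact topological manifolds with a \emph{reference map} $E\to B\pi$. The suspension spectra of the induced $\pi$-covers of the fibres form a family $P(E)$ of perfect modules. We use the following form of the topological index theorem \cite{DWW} and its additivity (\cite{BD} and \cite[Sections 4--6]{Ste}). It is obtained by pushing the excisive characteristic forward along the reference map.

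\begin{theorem}[Dwyer--Weiss--Williams, Badzioch--Dorabia\l a, Steimle]\label{thm:DWW}
The map $\chi(P(E))$ has a preferred nullhomotopy $\nu(E)$. It is compatible with pullbacks, fibrewise homeomorphisms, products with an interval, homotopies of the reference map, and homomorphisms of groups. If $E=E_1\cup_{E_0}E_2$ is a fibrewise splitting along a subbundle of codimension one, then $\nu(E)$ corresponds to $\nu(E_1)+\nu(E_2)-\nu(E_0)$ under the additivity of $K$-theory.
\end{theorem}

The \emph{torsion} $\tau(f)\in[\Sigma^{\infty+1}X_+,\Wh(\pi)]$ of a fibre homotopy equivalence $f\colon E\to E'$ over $B\pi$ is the difference between $\nu(E')$ and the transport of $\nu(E)$ along $P(f)$. It is natural in $X$, additive under composition, and zero for homeomorphisms. If $E=E'$ with the same reference map, then $\tau(f)=\pm[P(f)]$. We fix the overall sign of $\tau$ so that the next formula holds.

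\begin{lemma}\label{lem:handles}
Let $W\to X$ be a bundle of $h$-cobordisms with a reference map. Suppose that $W$ is obtained from $E\times I$ by attaching a family of $\lambda$-handles and then a family of $(\lambda+1)$-handles, both indexed by the same finite cover of $X$. Suppose also that lifts of both families of handles to the $\pi$-cover are given. Let $F$ be the family of free $\bS[\pi]$-modules on the fibres of the finite cover, and $\partial\colon F\to F$ the boundary map. Then
\[
\tau(E\to W)=(-1)^\lambda[\partial].
\]
\end{lemma}

\begin{proof}
In a cofibre sequence of families, nullhomotopies of $\chi$ for two terms determine one for the third. So pairs of bundles have relative nullhomotopies, and these satisfy excision by Theorem~\ref{thm:DWW}. The torsion compares the relative nullhomotopy for the zero family $P(W)/P(E)$ with the tautological one.

The handle filtration of this family has layers $\Sigma^\lambda F$ and $\Sigma^{\lambda+1}F$. By excision, their nullhomotopies are those of the bundles of handles relative to their attaching regions. The lifts reduce the reference maps of these bundles to the trivial group. As $\Wh(1)$ is contractible, both nullhomotopies are suspensions of the same nullhomotopy of $\chi(F)$. Comparing it with its transport along $\partial$ gives $[\partial]$, and each suspension contributes a sign.
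\end{proof}

\subsection{Traces}
Let $\T$ be the circle group. For a ring spectrum or spectral category $Q$ there is the Dennis trace $\tr\colon K(Q)\to\THH(Q)^{h\T}$, which is natural in exact functors between categories of perfect modules. For a connected space $B$ we have $\THH(\bS[\Omega B])\simeq\Sigma^\infty\cL B_+$, where $\cL B$ is the free loop space. The composite of $\Sigma^\infty B_+\to K(\bS[\Omega B])$ with the trace is the inclusion of the constant loops. See \cite{BHM,BGT,NS} for these facts.

For a spectrum $Z$ we have $(\T_+\wedge Z)^{h\T}\simeq\Sigma Z$. The collapse $\T_+\to S^0$ induces a map $\Sigma Z\to Z^{h\T}=F(\CP^\infty_+,Z)$. Its adjoint is the smash product of $Z$ with the \emph{circle transfer}
\[
\trf\colon\Sigma^{\infty+1}\CP^\infty_+\lra\bS.
\]

We need $\THH$ of the spectral category $Q$ freely generated by a finite quiver with a sphere $S^l$ on each arrow. It splits $\T$-equivariantly according to the number of arrows, which we call the \emph{weight}. The summand of weight $r\ge1$ is
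\begin{equation}\label{eq:weights}
\THH(Q)_r\simeq\T_+\wedge_{C_r}\bigvee_{\text{closed paths of length }r}(S^l)^{\wedge r},
\end{equation}
where paths have a starting vertex and $C_r$ rotates them (cf.\ \cite{CC}). Indeed, this part of the cyclic nerve is induced from the standard cyclic $(r-1)$-simplex, whose realisation is $\T\times\Delta^{r-1}$. The formula is natural in the quiver and in the generating spectrum, and it shows that $\THH(Q)_r$ is $rl$-connective.

A quiver with one vertex and one arrow gives the free ring spectrum $\bS\langle a\rangle$ on a class $a$ of degree $l$. We regard $1+a$ as a family of units over $S^l$.

\begin{lemma}\label{lem:free}
For $l\ge3$, the component of $\tr[1+a]$ of weight $0$ vanishes, and the component of weight $1$ generates $\pi_{l+1}((\T_+\wedge S^l)^{h\T})\cong\Z$.
\end{lemma}

\begin{proof}
The first claim follows from the augmentation $a\mapsto0$. For the second, use the equivalence $\bS\langle a\rangle\simeq\bS[\Omega S^{l+1}]$ under which $1+a$ is the canonical map $S^l\to\Omega S^{l+1}$. The underlying class of $\tr[1+a]$ is then given by the constant loops $S^{l+1}\to\cL S^{l+1}$. This map has a retraction, so it generates $H_{l+1}(\cL S^{l+1})=H_{l+1}(\T_+\wedge S^l)\cong\Z$.
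\end{proof}

\subsection{Some stable homotopy theory}\label{sec:stable}
Let $G=\Z/p$, and write $S^{k\rho}$ for $(S^k)^{\wedge p}$ with the action permuting the factors. We have $H^*(BG;\F_p)=\Lambda[x]\otimes\F_p[u]$, where $u$ is the Bockstein of $x$. The spectrum $D\coloneqq(S^{k\rho})_{hG}$ is the Thom spectrum of an oriented bundle over $BG$. We use three classical facts, all localised at $p$.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} We have $\pi_r(\bS)=0$ for $0<r<k$. The group $\pi_k(\bS)\cong\Z/p$ is generated by $\alpha_1$, which comes from $\pi_{k+3}(S^3)$. The class $\beta_1$ has degree $pk+p-2$, and $\alpha_1\beta_1\neq0$. See \cite[Section 4.4]{Rav}.

\item\label{S2} For $\alpha=\pm\alpha_1$, the map $\mathcal P(\alpha)\colon D\to\bS$ induced by $\alpha^{\wedge p}$ factors through $D'\coloneqq(S^{k\rho})_{h\Sigma_p}$. The lowest homotopy group of $D'$ is $\Z/p$, in degree $pk+p-2$, and a generator maps to $\beta_1$. The dual cohomology class pulls back to a unit multiple of $xu^{(p-3)/2}$ times the Thom class of $D$. This is due to Toda \cite{Tod}. In the notation of \cite[Chapter V]{BMMS}, it says that $\beta P^{p-1}(\alpha_1)$ is a unit multiple of $\beta_1$.

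\item\label{S3} The transfer $\trf$ is null on $\Sigma\CP^{p-3}_+$, by \ref{S1}. The induced map $\Sigma(\CP^\infty/\CP^{p-3})\to\bS$ is a unit multiple of $\alpha_1$ on the bottom cell. This holds because the cofibre of $\trf$ is $\Sigma^2\CP^\infty_{-1}$, and $P^1$ is nonzero on its bottom class.
\end{enumerate}

\subsection{The invariant}
Let $\cC$ be the set of nontrivial conjugacy classes of $\pi$. The composite
\[
K(\bS[\Omega B])\lra(\Sigma^\infty\cL B_+)^{h\T}\lra(\Sigma^\infty\cL B/B)^{h\T}
\]
is natural in the space $B$, and its target vanishes when $B$ is a point. It therefore extends naturally over the cofibre of assembly. Take $B=B\pi$, collapse each component of $\cL B\pi$ to a point, and use the trivial component as basepoint. This gives a map
\[
\textstyle\rk\colon\Wh(\pi)\lra F(\CP^\infty_+,\bigoplus_\cC\bS),
\]
which refines the Hattori--Stallings rank.

By \ref{S1} and \eqref{eq:numbers}, we may fix a $p$-local stable map $S^{2m}\to\CP^m_+$ representing the fundamental class. Restricting the adjoint of $\rk$ along it defines a homomorphism
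\[
\textstyle\bar\kappa\colon\pi_{n+1}(\Wh(\pi))\lra\bigoplus_\cC\pi_{2p^2-5}(\bS)_{(p)},
\]
which is natural in $\pi$. Only $\CP^m$ is involved in its definition, so the next lemma lets us discard highly connected summands of $\THH$.

\begin{lemma}\label{lem:discard}
Let $Z$ be a $2pk$-connective spectrum with $\T$-action, and $Z\to\bigoplus_\cC\bS$ an equivariant map. Then the induced map $\pi_{n+1}(Z^{h\T})\to\pi_{n+1}F(\CP^m_+,\bigoplus_\cC\bS)$ is zero.
\end{lemma}

\begin{proof}
It factors through $\pi_{n+1}$ of $F(S^{2m+1}_+,Z)^{h\T}$. This spectrum is an iterated extension of the $\Sigma^{-2i}Z$ for $0\le i\le m$, and $n+1+2m<2pk$.
\end{proof}

\begin{proposition}\label{prop:vanishing}
For every perfect $\bS[\pi]$-module $P$ and every based map $f\colon S^n\to\mathrm{Aut}(P)$, we have $\bar\kappa[f]=0$.
\end{proposition}

\begin{proof}
The class $f-1\in\pi_n(\mathrm{End}(P))$ determines a ring map $\bS\langle a\rangle\to\mathrm{End}(P)$ with $|a|=n$. The resulting exact functor from perfect $\bS\langle a\rangle$-modules to perfect $\bS[\pi]$-modules takes $[1+a]$ to $[f]$. Hence $\rk[f]$ is the image of $\tr[1+a]$ under an equivariant map $\THH(\bS\langle a\rangle)\to\bigoplus_\cC\bS$.

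Weight $0$ does not contribute, by Lemma~\ref{lem:free}. The weights at least $2$ are $2n$-connective, so they do not contribute by Lemma~\ref{lem:discard}. In weight $1$ we have an equivariant map from $\T_+\wedge S^n$ to a spectrum with trivial action. Such a map is the collapse to $S^n$ followed by some $b\colon S^n\to\bigoplus_\cC\bS$. Its contribution is therefore $\pm b\wedge\trf$. This vanishes $p$-locally over $\CP^m$ by \ref{S3}, since $m\le p-3$.
\end{proof}

\begin{corollary}\label{cor:kappa}
For a compact connected topological manifold $M$ with fundamental group $\pi$, the composite $\bar\kappa\circ\tau$ induces a homomorphism $\kappa\colon\Pi_n(M)\to\bigoplus_\cC\pi_{2p^2-5}(\bS)_{(p)}$.
\end{corollary}

\begin{proof}
Consider the exact sequence
\[
\pi_n(\hAut(M))\lra\pi_n(\hAut(M)/\Homeo(M))\lra\Pi_n(M)\lra0.
\]
An element of the middle group is a bundle $E\to S^n$ with a fibre homotopy equivalence $f\colon E\to S^n\times M$ that is the identity over the basepoint. Give $E$ the reference map induced by $f$ and $M\to B\pi$. Then $\tau(f)\in\pi_{n+1}(\Wh(\pi))$, and this defines a homomorphism by naturality with respect to the pinch map.

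If the element comes from $\pi_n(\hAut(M))$, then $E=S^n\times M$. As $B\pi$ is aspherical, the reference map of $E$ is homotopic to the standard one, relative to the base fibre. So $\tau(f)=\pm[P(f)]$, and Proposition~\ref{prop:vanishing} applies.
\end{proof}

\section{Torsion invariants of cyclic matrices}\label{sec:matrices}

We now find families of matrices on which $\bar\kappa$ does not vanish. Let $R$ be the space of tuples $s=(s_i)_{i\in G}$ of points in $S^k$, and let $R_0\subset R$ be the subspace where some $s_i$ is the basepoint $*$. The group $G$ permutes the coordinates, and $R/R_0=S^{k\rho}$. For a finite free $G$-complex $L$, put
\[
X\coloneqq L\times_GR,\qquad X_0\coloneqq L\times_GR_0,\qquad Y\coloneqq X/X_0.
\]
The $p$th smash power of the stable splitting $S^k\to\Sigma^\infty S^k_+$ is an equivariant stable section of $R_+\to S^{k\rho}$. It induces a stable section of $X_+\to Y$. We denote both by $\sigma$.

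The space $Y$ is the Thom space of an oriented bundle of rank $pk$ over $L/G$. By the Hurewicz map and the Thom isomorphism, a class $y\in\pi_n(Y)$ gives a class $h(y)\in H_j(L/G;\F_p)$. We set
\[
\langle y\rangle\coloneqq\big\langle xu^{(j-1)/2},h(y)\big\rangle\in\F_p.
\]

Write $z$ for a generator of the group $\Z$, and let $F=\bS[\Z]\wedge G_+$ be the free module with basis $(e_i)_{i\in G}$. View $\alpha=\pm\alpha_1$ as a based map $S^k\to\Omega^\infty\bS$. Define two $G$-equivariant families of endomorphisms of $F$ over $R$ by
\begin{equation}\label{eq:matrices}
f_+(e_i)=e_i+\alpha(s_i)\,z\,e_{i+1},\qquad f_-(e_{i+1})=e_{i+1}+\alpha(s_i)\,z^{-1}e_i.
\end{equation}
Since $G$ permutes the columns freely, an equivariant family is determined up to equivariant homotopy by the homotopy classes of the entries in one column. Both families consist of automorphisms, because $R$ is connected and they are the identity at $s=(*,\dots,*)$. They descend to families over $X$, so they define classes $[f_\pm]\in[\Sigma^{\infty+1}X_+,\Wh(\Z)]$.

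\begin{proposition}\label{prop:cyclic}
There is a unit $\gamma\in\F_p^\times$ such that for $\varepsilon=\pm1$ and all $y\in\pi_n(Y)$,
\[
\bar\kappa\big(y^*\sigma^*[f_\varepsilon]\big)=\gamma\,\varepsilon^\delta\langle y\rangle\cdot\alpha_1\beta_1\cdot[z^{\varepsilon p}].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the universal family.} Consider the cyclic quiver with vertex set $G$ and an arrow $a_i$ between $i$ and $i+1$, directed according to $\varepsilon$. Let $Q$ be the spectral category it generates freely, with $S^k$ on each arrow. The group $G$ acts on $Q$ by rotation. Replacing $\alpha(s_i)z^\varepsilon$ by $a_i(s_i)$ in \eqref{eq:matrices} gives an equivariant family $\tilde f$ of automorphisms of the sum of the $p$ representable $Q$-modules. It is carried to $f_\varepsilon$ by the $G$-invariant functor
\begin{equation}\label{eq:functor}
Q\lra\bS\langle a\rangle\lra\bS\langle z^\varepsilon\rangle\lra\bS[\Z].
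\end{equation}
Here the first map identifies all vertices and all arrows, and the second is the map of free ring spectra induced by $\alpha\colon S^k\to S^0$.

Only weights divisible by $p$ occur in $\THH(Q)$, and weight $r$ maps to the component of $z^{\varepsilon r}$ in $\cL B\Z$. The map $\rk$ ignores weight $0$, and Lemma~\ref{lem:discard} disposes of the weights at least $2p$. So only weight $p$ matters.

There are $p$ closed paths of length $p$. Both $C_p$ and $G$ permute them simply transitively, which identifies $G$ with $C_p\subset\T$. Reversing the arrows changes this identification by inversion. Thus \eqref{eq:weights} gives a $(\T\times G)$-equivariant equivalence
\[
\THH(Q)_p\simeq\T_+\wedge S^{k\rho},
\]
where $G$ acts on $\T$ through $\psi^\varepsilon$, for a faithful character $\psi$ that does not depend on $\varepsilon$. By naturality of \eqref{eq:weights}, the map from this summand to the copy of $\bS$ indexed by $z^{\varepsilon p}$ is
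\begin{equation}\label{eq:collapse}
\T_+\wedge S^{k\rho}\xrightarrow{\text{collapse}}S^{k\rho}\xrightarrow{\alpha^{\wedge p}}\bS.
\end{equation}

\emph{Step 2: the trace of the universal family.} We have a $G$-equivariant map
\[
\theta\colon\Sigma S^{k\rho}\xrightarrow{\sigma}\Sigma^{\infty+1}R_+\xrightarrow{[\tilde f]}K(Q)\xrightarrow{\tr}\THH(Q)_p^{h\T}\simeq\Sigma S^{k\rho}.
\]
We claim that its underlying degree is $\pm1$, with a sign independent of $\varepsilon$. To see this, forget the action. Unitriangular matrices are trivial in $K$-theory by additivity, and $p$ is odd, so Gaussian elimination gives $[\tilde f]=[1+a']$. Here $a'$ is the composite of the $p$ arrows. It is pulled back from the tautological map $S^{k\rho}\to Q(0,0)$. The functor to $Q$ from the free ring spectrum on $a'$ identifies weight $1$ with weight $p$. The claim thus follows from Lemma~\ref{lem:free} with $l=pk$.

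The map $\theta_{hG}$ is induced by a fibrewise map over $BG$. By the Thom isomorphism, it acts on $H_*(\Sigma D;\F_p)$ as multiplication by the same sign.

\emph{Step 3: a formula.} The canonical map $\Sigma S^{k\rho}\simeq\THH(Q)_p^{h\T}\to\THH(Q)_p$ followed by \eqref{eq:collapse} is a smash product of two equivariant maps. One is $\alpha^{\wedge p}$. The other is the $\T$-map $S^1\to\Sigma^\infty\T_+\to\bS$ that defines $\trf$, restricted along $\mathrm{id}\cdot\psi^\varepsilon\colon\T\times G\to\T$. Let $\mu\colon BG\times\CP^\infty\to\CP^\infty$ be induced by this homomorphism. Passing to homotopy orbits, we find that the $[z^{\varepsilon p}]$-component of $\rk(\sigma^*[f_\varepsilon])$ is adjoint to
\begin{equation}\label{eq:formula}
\begin{split}
\Sigma Y\wedge\CP^\infty_+&\lra\Sigma D\wedge\CP^\infty_+\xrightarrow{\theta_{hG}}\Sigma D\wedge\CP^\infty_+\xrightarrow{\Delta}D\wedge\Sigma(BG\times\CP^\infty)_+\\
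&\xrightarrow{\mu}D\wedge\Sigma\CP^\infty_+\xrightarrow{\mathcal P(\alpha)\wedge\trf}\bS,
\end{split}
\end{equation}
where $\Delta$ is the Thom diagonal. Rescaling $x$ and $u$ changes $\langle y\rangle$ only by a unit, so we may assume $u=c_1(\psi)$. Then $\mu^*c=c+\varepsilon u$ for the generator $c\in H^2(\CP^\infty;\F_p)$.

\emph{Step 4: evaluation.} By \ref{S2} and \ref{S3}, the last map in \eqref{eq:formula} factors $p$-locally through $D'\wedge\Sigma(\CP^\infty/\CP^{p-3})$. The lowest homotopy group of this spectrum is $\Z/p$, in degree $2p^2-5$, and a generator maps to $\alpha_1\beta_1$. By the Hurewicz theorem, this group is detected by mod $p$ homology. Hence the restriction of \eqref{eq:formula} along $y$ and $S^{2m}\to\CP^m_+$ is a multiple of $\alpha_1\beta_1$. Up to a unit independent of $\varepsilon$ and $y$, the coefficient is
\[
\big\langle xu^{(p-3)/2}(c+\varepsilon u)^{p-2},\ h(y)\times[\CP^m]\big\rangle=\binom{p-2}{\delta}\varepsilon^\delta\langle y\rangle.
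\]
Here we used $m=p-2-\delta$ and $(j-1)/2=(p-3)/2+\delta$. The binomial coefficient is a unit because $\delta\le p-2$.
\end{proof}

For the geometric construction we need $L$ to consist of configurations in a Euclidean space whose dimension does not depend on $p$. From now on, $L$ is a compact $G$-equivariant deformation retract of the space of injections $G\hookrightarrow\R^3$, with the structure of a finite free $G$-complex.

\begin{lemma}\label{lem:spherical}
There is a class $y\in\pi_n(Y)$ of $p$-power order with $\langle y\rangle\neq0$.
\end{lemma}

\begin{proof}
The map $H^r(BG;\F_p)\to H^r(L/G;\F_p)$ is injective for $r\le2(p-1)$; see \cite{CL} or \cite[Theorem 6.1]{BLZ}. As $j+1\le2(p-1)$, some mod $p$ homology class of $L/G$ pairs nontrivially with $u^{(j+1)/2}$. Its integral Bockstein has order $p$ and pairs nontrivially with $xu^{(j-1)/2}$. It corresponds to an element of order $p$ in $H_n(Y;\Z)$.

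The finite complex $Y$ is $(pk-1)$-connected, and $n\le pk+2p-3$ lies in its stable range. By \ref{S1} and the Atiyah--Hirzebruch spectral sequence, the Hurewicz map $\pi_n(Y)\to H_n(Y;\Z)$ is $p$-locally surjective with finite kernel. So this element lifts to a class of $p$-power order.
\end{proof}

\section{Cyclic families of $h$-cobordisms}\label{sec:geometry}

Let $V=\R/\Z\times D^{d-1}$ be the solid torus, and let $\hat V=\R/p\Z\times D^{d-1}$ be its $p$-fold cover, with deck group $G$. On both we use the projection to $\R/\Z=B\Z$ as reference map. We first realise the matrices \eqref{eq:matrices} by handles on $\hat V$, and then embed $\hat V$ in $V$.

\subsection{The handles}\label{sec:handles}
Attach a trivial $3$-handle to $V\times I$ near a point over $0\in\R/\Z$. The outgoing boundary is $N=V\sharp(S^3\times S^{d-3})$. We view $S^3$ as the group of unit quaternions. The summand $S^3\times S^{d-3}$ contains
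\begin{itemize}
\item the belt sphere $B=\{-1\}\times S^{d-3}$,
\item a dual sphere $A'=S^3\times\{\mathrm{pt}\}$ with its product framing, and
\item a region $U=S^3\times D^3\times D^{d-6}$, where $D^3\times D^{d-6}\subset S^{d-3}$ misses $\mathrm{pt}$.
\end{itemize}

We push a finger of $A'$ once around the circle and into $U$, as follows. Since $d\ge7$, the disc $D^{d-6}$ has a radius. Multiply $\{1\}\times D^3$ by this radius, and enlarge both factors slightly beyond $\partial U$. This gives a $4$-disc, disjoint from $A'\cup B$, whose boundary meets $U$ exactly in $\{1\}\times D^3\times\{0\}$. Tube this boundary to $A'$ along an arc that avoids $U\cup B$ and runs once around $\R/\Z$.

The resulting sphere $A$ is isotopic to $A'$ relative to a neighbourhood of $B$, and it inherits a framing. Choose disjoint small discs $O_\pm$ around $\pm1\in S^3$. We arrange that the framed tube around $A$ meets $U$ in $O_+\times D^3\times\frac12D^{d-6}$, with $O_+\times\frac12D^{d-6}$ as normal disc, and that the tube around $B$ meets $U$ in $O_-\times D^3\times D^{d-6}$.

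By \ref{S1}, the class $\alpha_1$ is represented by a family of smooth maps $\bar\alpha_s\colon D^3\to S^3$, for $s\in S^k$, which are equal to $1$ near $\partial D^3$ and for $s=*$. Define a framed sphere $A(s)$ by applying the diffeomorphism
\[
U\lra U,\qquad(q,v,w)\longmapsto(\bar\alpha_s(v)\,q,\ v,\ w)
\]
to the part of the tube around $A$ that lies in $U$. This diffeomorphism is the identity near the places where the tube enters $U$, so $A(s)$ is embedded. Moreover $A(*)=A$.

In the $p$-fold cover $\hat N$ of $N$ we have lifts $B_i$, $U_i$, and $A_i(s)$ for $i\in G$. We number them so that $B_i$ meets $U_i$, and $A_i(*)$ meets $B_i$ and $U_{i+1}$. For every $s\in R$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item\label{a} The tubes around the spheres $A_i(s_i)$ are pairwise disjoint. Indeed, $A_i(s_i)$ varies only in $U_{i+1}$, which the other tubes do not meet.
\item\label{b} The spheres $A_i(s_i)$ and $B_i$ meet transversely in a single point, near which they do not depend on $s$. Their tubes form a copy $H_i$ of the plumbing $H=(S^3\times S^{d-3})\setminus\mathrm{int}(D^d)$.
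\item\label{c} The only other intersections of tubes are between those of $A_i(s_i)$ and $B_{i+1}$. These are empty if $s_i=*$.
\end{enumerate}
Let $\hat W_s$ be obtained from $\hat V\times I$ by attaching the $p$ lifted $3$-handles, and then $4$-handles along the spheres $A_i(s_i)$. Let $\hat E_s$ be its outgoing boundary. These form $G$-equivariant smooth bundles over $R$, which are trivial near $\partial\hat V$.

\begin{lemma}\label{lem:matrices}
Each $\hat W_s$ is an $h$-cobordism. Relative to $\hat V$, the handles have indices $3$ and $4$, and the family of boundary maps is $f_+$. Relative to $\hat E_s$, they have indices $d-3$ and $d-2$, and the family of boundary maps is $f_-$. The same $\alpha=\pm\alpha_1$ occurs in both.
\end{lemma}

\begin{proof}
Lift all $3$-handles to the $\Z$-cover so that they lie over $0\in\R$. Lift the $4$-handles so that they meet the lifted $3$-handles at the points in \ref{b}. These choices are $G$-invariant.

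The entries of the first boundary map are the Pontryagin--Thom collapses of the attaching spheres onto the normal discs of the belt spheres. By \ref{b}, the diagonal entries are constant of degree $\pm1$, and we orient the handles to make them $1$. By \ref{c}, the only other entry in column $i$ is given by
\[
D^3/\partial D^3\xrightarrow{\bar\alpha_{s_i}}S^3\lra O_-/\partial O_-.
\]
It carries the label $z$, because the finger runs once around the circle. So the boundary map is $f_+$ for some $\alpha=\pm\alpha_1$.

In the dual decomposition the two kinds of spheres exchange roles. We again orient the handles to make the diagonal entries $1$. The other entry in column $i+1$ has label $z^{-1}$. It is the collapse of $B_{i+1}\cap U_{i+1}=D^3\times D^{d-6}$ onto $O_+\times\frac12D^{d-6}$ given by
\[
(v,w)\longmapsto(-\bar\alpha_{s_i}(v)^{-1},w).
\]
Stably this is $\pm\alpha(s_i)$. The sign is a product of degrees of maps that depend neither on $k$ nor on $\bar\alpha$, so we may determine it by replacing $\bar\alpha$ with a single map of degree one. In that case the two matrices record the intersection numbers of the $A$'s with the $B$'s, and of the $B$'s with the $A$'s, in the orientable manifold $\hat N$. These differ by one overall sign. As the diagonal entries agree, the sign is $+$.

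Both boundary maps are equivalences, and all handle indices are at least $3$ from either end. Hence $\hat W_s$ is an $h$-cobordism.
\end{proof}

If one link of the cycle is absent, the handles can be cancelled in turn.

\begin{lemma}\label{lem:trivial}
Over $R_0$, the bundle $\hat E$ is $G$-equivariantly diffeomorphic to $R_0\times\hat V$, relative to the boundary.
\end{lemma}

\begin{proof}
Surgery on either factor of $S^3\times S^{d-3}$ gives $S^d$. By the disc theorem, there is thus a diffeomorphism $\varphi$, relative to the boundary, from the result of surgery on the $3$-sphere in $H$ to the result of surgery on the $(d-3)$-sphere. We fix one.

Call $J\subset G$ \emph{admissible} for $s$ if $s_i=*$ whenever $i\notin J$ and $i+1\in J$. For such $J$, properties \ref{a} and \ref{c} allow us to perform surgery on $\hat N$ along the $B_i$ with $i\in J$ and the $A_i(s_i)$ with $i\notin J$. Call the result $\hat N_J$. Then $\hat N_\varnothing=\hat E_s$ and $\hat N_G=\hat V$. If $i\notin J$ and both $J$ and $J\cup\{i\}$ are admissible, then $H_i$ misses the other surgery tubes. Applying $\varphi$ in $H_i$ gives a diffeomorphism $\hat N_J\to\hat N_{J\cup\{i\}}$.

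Suppose that $s_l=*$. Adding the indices in the order $l+1,l+2,\dots,l+p$ passes through admissible sets only. This gives a diffeomorphism $\hat E_s\to\hat V$, which is continuous on the closed set $\{s_l=*\}$.

Suppose that also $s_{l'}=*$. Cutting the cycle after $l$ and after $l'$ divides $G$ into two intervals. By \ref{c}, the plumbings of one interval are disjoint from those of the other. The orders given by $l$ and by $l'$ agree on each interval, so they define the same diffeomorphism. The trivialisations therefore glue over $R_0$. The result is equivariant, because $G$ permutes all the data.
\end{proof}

\subsection{Rotating the cycle}\label{sec:rotating}
We associate a closed braid to each configuration $\omega=(\omega_i)_{i\in G}\in L$. Choose a smooth partition of unity $b_0+b_1+b_2=1$ on $[0,1]$ with $b_0=1$ near $0$, with $b_1=1$ near $1$, and with $b_0b_1=0$. Define a smooth loop
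\[
\Gamma_\omega\colon\R/p\Z\lra\R^3\times\R^3\subset\R^{d-1},\qquad\Gamma_\omega(i+r)=\big(b_0(r)\omega_i+b_1(r)\omega_{i+1},\ b_2(r)\omega_i\big),
\]
where $i\in G$ and $r\in[0,1]$. This uses $d\ge7$ again. For fixed $r$, the $p$ points $\Gamma_\omega(i+r)$ are distinct. As $L$ is compact, there is a small $\eta>0$ such that
\[
\iota_\omega\colon\hat V\lra\mathrm{int}(V),\qquad(r,w)\longmapsto\big(r,\ \eta\,\Gamma_\omega(r)+\eta^2w\big)
\]
is an embedding for all $\omega\in L$. It commutes with the reference maps, and $\iota_{g\omega}\circ g=\iota_\omega$ for $g\in G$.

Attach the handles of $\hat W_s$ to $V\times I$ by means of $\iota_\omega$. By equivariance, this defines a bundle $W\to X=L\times_GR$ of $h$-cobordisms on $V$. Its outgoing boundary has fibres
\[
\big(V\setminus\iota_\omega(\mathrm{int}\,\hat V)\big)\cup\hat E_s,
\]
and Lemma~\ref{lem:trivial} trivialises it over $X_0$. It is thus pulled back from a smooth $V$-bundle $E\to Y$ with trivialised boundary, which is classified by a based map
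\begin{equation}\label{eq:classifying}
Y\lra B\Diff_\partial(V).
\end{equation}

\section{Infinite generation in automorphism spaces}

\subsection{Proof of Theorem~\ref{thm:class}}
The homomorphism $\kappa$ is that of Corollary~\ref{cor:kappa}. Choose $y\in\pi_n(Y)$ as in Lemma~\ref{lem:spherical}. After passing to a multiple, we may assume that $\gamma\langle y\rangle=1$, with $\gamma$ as in Proposition~\ref{prop:cyclic}. Let $\xi$ be the image of $y$ under \eqref{eq:classifying}. It has $p$-power order.

The space $V$ is aspherical and the pair $(V,\partial V)$ is $(d-2)$-connected. Hence the space of self-maps of $V$ that fix $\partial V$ is contractible. Every $V$-bundle with trivialised boundary therefore has a fibre homotopy trivialisation relative to the boundary, which is unique up to contractible choice.

Now embed $V$ in $\mathrm{int}(M)$ with core $t$. Choose the reference map of $M$ so that it restricts on $V$ to the projection followed by $t\colon B\Z\to B\pi_1(M)$. Extend $E$ and $W$ trivially over the rest of $M$, to bundles $E^M\to Y$ and $W^M\to X$. The trivialisation of $E$ extends by the identity to a fibre homotopy equivalence $f\colon E^M\to Y\times M$. In particular $\xi_t\in\Pi_n(M)$.

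By uniqueness, the pullback of $f$ to $X$ is homotopic to the inclusion of the outgoing boundary of $W^M$ followed by a retraction onto the incoming boundary $X\times M$. Lemmas~\ref{lem:handles} and~\ref{lem:matrices} therefore give
\[
\tau(f)|_X=(-1)^{d-3}t_*[f_-]-(-1)^3t_*[f_+]=t_*\big([f_+]-(-1)^d[f_-]\big).
\]
As $\sigma$ is a stable section of $X_+\to Y$, applying $\sigma^*$ to this class recovers $\tau(f)$. By Proposition~\ref{prop:cyclic} and the naturality of $\bar\kappa$, we obtain
\[
\kappa(\xi_t)=\bar\kappa(y^*\tau(f))=\alpha_1\beta_1\cdot\big([t^p]-(-1)^{d+\delta}[t^{-p}]\big).
\]
Since $d+\delta$ is odd, this is the required formula.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
Every orientation-preserving $t\in\pi_1(M)$ is the core of an embedding $V\hookrightarrow\mathrm{int}(M)$. In the smooth case this follows from general position; for topological manifolds see \cite{KS}. Let $\mathcal G$ be one of the groups $\Diff_\partial(M)$, $\Diff(M)$, $\Homeo_\partial(M)$, and $\Homeo(M)$. The classes $\xi_t$ generate a subgroup of $\pi_n(B\mathcal G)$ that is annihilated by the order of $\xi$, which is a power of $p$.

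By Theorem~\ref{thm:class} and \ref{S1}, this subgroup surjects onto the span of the elements $[t^p]+[t^{-p}]$ in $\bigoplus_\cC\F_p$. As $p$ is odd, these elements are nonzero whenever $t^p\ne1$, and two of them are either equal or have disjoint supports. If there are many $p$th powers, the span is therefore infinite. An infinite abelian $p$-group of finite exponent contains an infinite direct sum of copies of $\Z/p$.\qed

\subsection{Groups with many $p$th powers}

\begin{lemma}\label{lem:groups}
Let $\pi$ be a finitely generated group and $r\ge1$. The $r$th powers in $\pi$ lie in infinitely many conjugacy classes in each of the following cases.
\begin{enumerate}
\item $\pi$ has arbitrarily large finite quotients.
\item $\pi$ has an undistorted infinite cyclic subgroup.
\item $\pi$ has elements of arbitrarily large finite order.
\end{enumerate}
Taking $r=2p$, such a fundamental group has many $p$th powers for every prime $p$.
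\end{lemma}

\begin{proof}
For (i), suppose that the $r$th powers lie in $c<\infty$ conjugacy classes. In a finite quotient, the set of orders of $r$th powers has at most $c$ elements and is closed under taking divisors. The latter property shows that this set can only grow on passing to a larger quotient. The finite quotients form a directed system, so these sets are eventually constant. Hence the finite quotients have bounded exponent. By the solution of the restricted Burnside problem \cite{Zel}, they have bounded order, which is a contradiction.

For (ii), the stable word length $\lim_i|g^i|/i$ is invariant under conjugation. It takes infinitely many values on the $r$th powers in an undistorted infinite cyclic subgroup. For (iii), the $r$th powers have infinitely many different orders.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
By Lemma~\ref{lem:groups}, a residually finite fundamental group is finite or has many third powers. The implication from (i) to (ii) is \cite[Theorem 6.1]{BKK}. Statements (ii) and (iii) are equivalent, because a connected $H$-space is of finite type if and only if its homotopy groups are finitely generated. Clearly (ii) implies (iv). Finally, (iv) implies (i) by Theorem~\ref{thm:main} with $p=3$.
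\end{proof}

\section{Infinite generation in embedding spaces}

\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Let $T$ be a closed tubular neighbourhood of $N$, and put $C=M\setminus\mathrm{int}(T)$. Isotopy extension gives an exact sequence
\[
\pi_n(\Emb(T,M),\mathrm{inc})\lra\pi_n(B\Diff_\partial(C))\lra\pi_n(B\Diff_\partial(M)).
\]
Choose loops $t_1,t_2,\dots$ in one component of $C$ that are nullhomotopic in $M$, such that the conjugacy classes of the $t_i^p$ are nontrivial and pairwise distinct up to inversion. These loops preserve orientation, so they are the cores of embeddings $V\hookrightarrow\mathrm{int}(C)$.

In $M$ there are only finitely many isotopy classes of framed nullhomotopic circles. After passing to a subsequence, all $\xi_{t_i}$ thus have the same image in $\pi_n(B\Diff_\partial(M))$. By Theorem~\ref{thm:class}, the differences $\xi_{t_i}-\xi_{t_1}$ generate an infinite torsion subgroup of $\pi_n(B\Diff_\partial(C))$. This subgroup lies in the image of $\pi_n(\Emb(T,M),\mathrm{inc})$, which is therefore not finitely generated.

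The homotopy fibre of $\Emb(T,M)\to\Emb(N,M)$ over the inclusion is the space of automorphisms of the normal bundle of $N$. Its $n$th homotopy group is finitely generated, by induction over the cells of $N$ (see \cite[Section 1.2.3]{BKK}). So $\pi_n(\Emb(N,M),\mathrm{inc})$ is not finitely generated either.
\end{proof}

\end{document}
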